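\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.35in]{geometry}

\newcommand{\af}{\mathrm{af}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\SP}{\#\mathsf{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\epsilon}

\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[prop]{Example}

\begin{document}
\title[A positive formula for the Pontryagin product]{A positive formula for the Schubert structure constants in the homology of the affine Grassmannian}
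\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a finite, subtraction-free formula for the product of two arbitrary Schubert classes in the homology of the affine Grassmannian of any simple group. Each term is computable in time polynomial in the rank and the lengths. Thus an explicit factorial times each structure constant lies in $\SP$. By Peterson's theorem the same holds for the three-point genus zero Gromov--Witten invariants of all flag varieties $G/P$, in every Lie type and every degree.
\end{abstract}

\maketitle

\section{Introduction}
Let $G$ be a simple, simply connected complex algebraic group with Weyl group $W$ and affine Weyl group $W_\af$. Write $W_\af^0$ for the set of shortest representatives of $W_\af/W$. The homology of the affine Grassmannian $\Gr_G$ is a ring under the Pontryagin product, with Schubert basis $\{\xi_w\mid w\in W_\af^0\}$. Define integers $d_{uv}^w$ by
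\begin{align}
\xi_u\xi_v=\sum_{w\in W_\af^0}d_{uv}^w\,\xi_w.
\end{align}
For $G=SL_{k+1}$ these are the structure constants of the $k$-Schur functions \cite{L1}. For every $G$ they are the three-point Gromov--Witten invariants of $G/B$ \cite{P,LS1}. Hence they are nonnegative, and a central problem of affine Schubert calculus is to find a formula that shows it.

Positive Pieri rules, in which one factor is special, were found for $SL_n$ in \cite{L1}, for $Sp_{2n}$ in \cite{LSS}, and for $SO_{2n+1}$ in \cite{Pon}. Lam and Shimozono \cite{LS2} gave an equivariant one for $SL_n$. For two arbitrary factors there has been recent progress on the ordinary cohomology of the type $A$ flag variety, that is, on the invariants of degree zero. Spink and Tewari \cite{ST} wrote these as weighted sums of squares of signed counts, and Lam \cite{L2} gave a rule using linear algebra over $\mathbb F_2$ with exponentially large matrices. Hodges and Yin, after first using random reference flags \cite{HY1}, proved that these numbers lie in $\SP$ \cite{HY2}. A function is in $\SP$ if it counts strings of polynomial length that pass a polynomial-time test; see \cite{Pak}. None of these formulas treats curves of positive degree or the other Lie types.

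Our first main result (Theorem \ref{T:integral}) writes every $d_{uv}^w$ as the integral of an explicit sum of squares over a product of copies of $SU(2)$. Our second main result turns this into an exact finite count. The input consists of the type of $G$, its rank in unary, and reduced words.

\begin{thm}\label{T:main}
There is an absolute constant $c$ such that the function
\[
(G,u,v,w)\longmapsto (n^c)!\;d_{uv}^w,\qquad n=\operatorname{rk}G+\ell(u)+\ell(v)+\ell(w)+2,
\]
is in $\SP$.
\end{thm}

\begin{cor}\label{C:GW}
There is an absolute constant $c$ such that $\big((\operatorname{rk}G+1)^c\big)!$ times the three-point genus zero Gromov--Witten invariant $\langle\sigma^u,\sigma^v,\sigma^w\rangle_d$ of $G/P$ is in $\SP$, as a function of $(G,P,u,v,w,d)$.
\end{cor}

The proof constructs the formula, and it uses no advice, no choice of generic point and no unproved hypothesis. It falls short of a Littlewood--Richardson rule in three ways. We cannot remove the factorial, so in type $A$ and degree zero \cite{HY2} is stronger. The objects counted are strings, not tableaux. We also do not treat the equivariant constants of positive degree in the simple roots.

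We start from the harmonic forms of Kostant \cite{Ko} and Kumar \cite{Ku1}, whose relevance to positivity was pointed out in \cite{ST}. They do not apply directly, because the Pontryagin product is not holomorphic. We repair this by moving the singular point of a loop, in the spirit of Beilinson and Drinfeld. The resulting series is infinite, but it belongs to a family with constant integral, so it can be truncated exactly. The numbers being squared are still signed sums. A random walk on a solvable group replaces them by single determinants. Finally, the exponentially small negative terms left over from these steps are absorbed by positive ones.

\section{The homology of $\Gr_G$}
We recall Peterson's coefficients $j_w^x$ and the harmonic forms, and then set up a language for positive formulas.

\subsection{Peterson's coefficients}
Let $K\subset G$ be a maximal compact subgroup, $B\subset G$ a Borel subgroup, and $T=K\cap B$. Let $LK$ be the group of Laurent polynomial loops in $K$, and let $\Omega K$ be the subgroup of loops with value $1$ at $t=1$. Then $LK/T$ is the affine flag variety, with Schubert varieties $X_x$ for $x\in W_\af$, and $\Omega K\cong LK/K=\Gr_G$. Define $j_w^x\in\Z$, for $\ell(x)=\ell(w)$, by letting $\sum_xj_w^x[X_x]$ be the image of $\xi_w$ in $H_*(LK/T)$. These are the constant coefficients of Peterson's element $j_w$.

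\begin{prop}[\cite{P,L1,LS1}]\label{P:Peterson}
We have $d_{uv}^w=j_u^{wv^{-1}}$ if $\ell(wv^{-1})=\ell(u)=\ell(w)-\ell(v)$, and $d_{uv}^w=0$ otherwise.
\end{prop}

From now on fix $w\in W_\af^0$ and $x\in W_\af$ of the same length $\ell\ge1$, and put
\[
n=\operatorname{rk}G+\ell+2,\qquad N_0=2\ell^2.
\]
We write $\poly$ for a quantity at most $n^{O(1)}$. Later we choose a large power $N$ of $n$. The exponents hidden in $\poly$ and in $N^{O(1)}$ do not depend on that choice.

\subsection{Averages}
A function is \emph{efficient} if it is computable in time $N^{O(1)}$ and has values in $\frac1{m!}\Z[\ii]$, where $m=N^{O(1)}$ depends only on $n$. A Gaussian rational is \emph{small} if its numerator and denominator are at most $N^{O(1)}$ in absolute value. Dividing polynomially many times by small numbers preserves efficiency.

A quantity is an \emph{average} if it has the form
\[
\frac1{m!}\sum_{\iota=1}^{m!}f(\iota)
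\]
with $m=N^{O(1)}$ and $f$ efficient. It has \emph{bound} $b$ if $|f|\le b$, and it is \emph{positive} if $f\ge0$. If the quantity is real we take $f$ real. A matrix is an average if its entries are, uniformly in the indices.

Passing to product index sets gives the following rules. A sum or product of polynomially many averages is an average, and the bounds add or multiply. One may also sum over an index set whose elements can be computed from their ranks in polynomial time and whose size divides some $m!$; the bound is multiplied by that size. These operations preserve positivity. If a quantity is a positive average, then $(2m)!$ times it is in $\SP$, for a suitable $m$. So our goal is to prove that $j_w^x$ is a positive average.

The following lemma is proved in Appendix \ref{S:cubature}.

\begin{lem}\label{L:cub}
Let $D=N^{O(1)}$. The following measures have cubature rules that are exact for polynomials of degree at most $D$, with $N^{O(1)}$ small nodes and positive efficient weights.
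\begin{enumerate}
\item Haar measure on $SU(2)$. The nodes form a product grid in the three exponentiated Euler angles, with more than $D$ values for each angle. All weights are at least $N^{-O(1)}$.
\item A centered Gaussian measure on $\mathbb R$ with small variance. The nodes are $j/R$ with $|j|\le R^2$, for some $R=N^{O(1)}$. Those with $0\le j\le D$ have weight at least $R^{-2}$.
\end{enumerate}
\end{lem}

\subsection{Harmonic forms}
Let $\fa=\fg[t,t^{-1}]$, let $\fb\subset\fa$ be the Iwahori subalgebra, and let $\fu=\mathfrak n\oplus t\fg[t]$. Normalize the invariant form of $\fg$ so that short roots have squared length $2$. Let $\ip XY$ be the constant term of its extension to $\fa$. It identifies $\fu$ with the graded dual of $\fa/\fb$. The compact form gives a Hermitian norm on $\fu$.

Choose an orthogonal basis $\{e_a\}$ of $\fu$ consisting of Chevalley root vectors times powers of $t$ and of vectors $H_jt^m$. Here $\{H_j\}$ is an orthogonal basis of the Cartan subalgebra, chosen in the coroot lattice with coordinates at most $\poly$. Let $\beta_a$ be the affine root of $e_a$.

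Put $V=\bigwedge^\ell\fu$. Each monomial $e_I\in V$ has a \emph{weight} $\eta$, a \emph{height} $\mathrm{ht}(\eta)$, and a \emph{degree} in $t$. Let $\Pi^h$ and $\Pi_d$ be the projections to height $h$ and to degree $d$. Let $e_x$ be the wedge of the root vectors for $\Phi_x=\{\beta>0\mid x\beta<0\}$, let $\eta_x$ be its weight, and let $h_0=\mathrm{ht}(\eta_x)$. With $\rho$ the affine Weyl vector, put
\[
\tau(\eta)=(\rho,\eta)-\tfrac12(\eta,\eta).
\]
By \cite{GL,Ku1}, $\tau$ is a nonnegative integer on the weights of $V$, and $\eta_x$ is the only weight of $U(\fu)e_x$ at which it vanishes. Since $(\eta,\eta)\le6\ell^2$, every other weight of $U(\fu)e_x$ satisfies
\begin{align}\label{E:tau}
\tau(\eta)\ge \mathrm{ht}(\eta)/(3\ell^2+1).
\end{align}
Define an element of the completion of $V\otimes\bar V$ by
\begin{align}\label{E:Psi}
\Psi=\sum_{I,J}\Psi_{IJ}\,e_I\otimes\bar e_J=\sum_{a_1,\dots,a_j}\frac{v\otimes\bar v}{\|e_x\|^2\prod_{i=1}^j\tau(\eta_i)\|e_{a_i}\|^2}.
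\end{align}
Here $v=\ad e_{a_j}\dotsm\ad e_{a_1}(e_x)$ and $\eta_i=\eta_x+\beta_{a_1}+\dots+\beta_{a_i}$, and the sum is over all sequences with $v\neq0$. The term with $j=0$ is denoted $\Psi_0$.

Regard $v\in V$ as an $\ell$-form on $\fa$. Regard $\bar v$ as the complex linear $\ell$-form that is conjugate to $v$ on the compact form. Set
\[
\Theta=\ii^{\,\ell^2}\sum_{I,J}\Psi_{IJ}\,e_I\wedge\bar e_J,\qquad \varkappa=\prod_{\beta\in\Phi_{x^{-1}}}(\rho,\beta).
\]

\begin{thm}[\cite{Ko,Ku1,KK}; see {\cite[Chapters 3 and 11]{Ku2}}]\label{T:KK}
The form $\Theta$ is a cocycle of $\fa$ relative to the Cartan subalgebra. The corresponding invariant form on $LK/T$ has integral $\delta_{xy}(2\pi)^\ell/\varkappa$ over $X_y$, for every $y$ of length $\ell$.
\end{thm}

The expansion \eqref{E:Psi} is the usual series for the harmonic form, written out as in \cite{ST}. Note that $\Psi_{IJ}=0$ unless $e_I$ and $e_J$ have the same weight.

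\begin{lem}\label{L:growth}
In degrees $d\le N$, the coefficient $\Psi_{IJ}$ is an average with bound $\exp(\poly\sqrt N)$. In any degree $d$ we have $|\Psi_{IJ}|\le\exp(\poly\sqrt{d+1})$.
\end{lem}
\begin{proof}
Expand each $\ad e_{a_i}$ in the monomial basis, on both sides of \eqref{E:Psi}. Paths through a second weight with $\tau=0$ sum to zero, and we omit them. The heights along a path increase strictly and are at most $H=\poly\cdot(d+1)$. Once they are chosen, there are $\poly$ choices at each step. By \eqref{E:tau}, a path with $j$ steps has weight at most $2^{\poly}\poly^j/j!$. So the bound is
\[
2^{\poly}\sum_j\binom Hj\frac{\poly^j}{j!}\le 2^{\poly}\exp\big(2\sqrt{H\cdot\poly}\big).\qedhere
\]
\end{proof}

Thus $\Theta$ extends continuously to loops that are holomorphic on an annulus around the unit circle, and it remains a cocycle there. If $\phi$ is a smooth map from a compact manifold to such loops in $G$, then $\phi^*\Theta:=\Theta(\phi^{-1}d\phi)$ is closed. Its integral is therefore invariant under homotopies of $\phi$.

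\section{An integral formula and an alternating formula}

\subsection{Bott--Samelson coordinates}
Let $w=r_{i_1}\dotsm r_{i_\ell}$ be reduced, and let $\varphi_i:SU(2)\to LK$ be the simple root homomorphisms. For $k=(k_1,\dots,k_\ell)\in SU(2)^\ell$ put
\[
\gamma=\varphi_{i_1}(k_1)\dotsm\varphi_{i_\ell}(k_\ell),\qquad\Omega=\gamma^{-1}d\gamma,
\]
where $d$ differentiates in $k$. The Bott--Samelson manifold $Z$ is the quotient of $SU(2)^\ell$ by the usual twisted action of $(S^1)^\ell$, which multiplies $\gamma$ on the right by elements of $T$. The map $\gamma\gamma(1)^{-1}:Z\to\Omega K$ represents $\xi_w$. Both $\Ad\gamma$ and $\Omega$ involve only powers $t^m$ with $|m|\le2\ell$.

Let $\omega_j$ be the lower left entry of $k_j^{-1}dk_j$. Define the \emph{density} of a top form on $Z$ as follows: pull it back to $SU(2)^\ell$, work modulo the diagonal entries of the $k_j^{-1}dk_j$, and divide by $\prod_j\ii\,\omega_j\wedge\bar\omega_j$. Those diagonal entries pair triangularly with the generators of $(S^1)^\ell$. Integration along the fibers then shows that the integral over $Z$ is $(2\pi)^\ell$ times the Haar integral of the density.

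Let $f_i$ be the negative Chevalley generators, and put
\[
E_j=\Ad\big(\varphi_{i_{j+1}}(k_{j+1})\dotsm\varphi_{i_\ell}(k_\ell)\big)^{-1}f_{i_j}.
\]

\begin{lem}\label{L:Omega}
We have $\Omega=\sum_j\zeta_jE_j+\beta$, where $\beta$ has values in $\fb$ and the $\zeta_j$ are one-forms such that $\prod_j\ii\,\zeta_j\wedge\bar\zeta_j$ has density $1$.
\end{lem}
\begin{proof}
Appending the $j$-th factor conjugates $\Omega$ and adds the image of $k_j^{-1}dk_j$. That image and the conjugate of the previous $\beta$ both lie in $\fb+\mathbb Cf_{i_j}$. Let $\zeta_j$ be the coefficient of $f_{i_j}$ in their sum. Then $\zeta_j-\omega_j$ is a form in $k_1,\dots,k_{j-1}$, and the claim follows by triangularity.
\end{proof}

\subsection{Moving the singular point}
Fix $\delta=n^{-c_1}$, with $c_1$ a sufficiently large constant. Let $z$ be a small number with $1-2\delta\le|z|\le1-\delta$. For a complex parameter $s$ with $|s|\le1+\delta/2$, put
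\[
q=s\bar z,\qquad\mu(t)=\frac{t+z}{1+qt},\qquad p_s=\gamma(z)\,\gamma\big(z+s(\bar z^{-1}-z)\big)^{-1}.
\]
Since $\gamma$ is unitary on the circle, $\|\Ad p_s-1\|\le\poly\cdot\delta$. For our choice of $\delta$, the element $p_s$ therefore has a Gauss decomposition $p_s=u\,a^2u^-$ with all factors near $1$. Put $b_s=ua\in B$ and
\begin{align}
\phi_s(t)=\gamma(\mu(t))\,\gamma(z)^{-1}\,b_s.
\end{align}
This loop is well defined on $Z$.

At $s=0$ we have $q=0$ and $b_0=1$. At $s=1$ the map $\mu$ preserves the unit circle and $b_1b_1^*=\gamma(z)\gamma(z)^*$. Thus \emph{$\phi_1$ is a loop in $K$}.

Define
\[
Y_j=\Ad\gamma(z)\big(E_j(\mu(t))-E_j(z)\big)\bmod\fb,\qquad Y=Y(k,z,q)=Y_1\wedge\dots\wedge Y_\ell,
\]
using Laurent expansions on the unit circle. Each coordinate of $Y$ is a polynomial in $z^{\pm1}$, $q$ and the entries of $k$. Let $D_{IJ}(k,s)$ be the density of $\ii^{\,\ell^2}\phi_s^*(e_I\wedge\bar e_J)$. It is a $2\ell\times2\ell$ determinant.

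\begin{lem}\label{L:family}
Let $e_I$ and $e_J$ have degree $d$.
\begin{enumerate}
\item $D_{IJ}$ is holomorphic in $s$, and $|D_{IJ}|\le2^{\poly}(1+\delta/4)^{-d}$.
\item $D_{IJ}$ vanishes to order at least $d-N_0$ at $s=0$. Its coefficient of $s^j$ is a polynomial of degree at most $(j+1)\poly$ in the entries of $k$. This coefficient is efficient for small $k$ and $j,d\le N$.
\item For $v\in V$ we have $\phi_s^*v=\ip{b_sv}{Y}\,\zeta_1\wedge\dots\wedge\zeta_\ell$.
\item For every $s$,
\begin{align}\label{E:family}
j_w^x=\varkappa\int_{SU(2)^\ell}\sum_{I,J}\Psi_{IJ}D_{IJ}(k,s)\,dk.
\end{align}
\end{enumerate}
\end{lem}
\begin{proof}
A direct computation gives
\begin{align}\label{E:MC}
\phi_s^{-1}d\phi_s=\Ad\big(b_s^{-1}\gamma(z)\big)\big(\Omega(\mu(t))-\Omega(z)\big)+b_s^{-1}db_s.
\end{align}
This is holomorphic and at most $2^{\poly}$ on $1\le|t|\le1+\delta/4$. The form $\bar e_J$ reads coefficients of powers $t^{m}$ with $m\ge0$ and total exponent $d$. Cauchy's estimate gives (1).

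For $|i|\le2\ell$, the coefficient of $t^m$ in $\mu(t)^i$ vanishes to order at least $m-2\ell$ at $q=0$. This gives the order of vanishing in (2). The Taylor series of $b_s$ and $db_s$ are computed by Gaussian elimination in the adjoint representation. Since $p_0=1$, only small numbers are inverted, and the rest of (2) follows.

For (3), insert Lemma \ref{L:Omega} into \eqref{E:MC}. The function $\beta(\mu(t))-\beta(z)$ is holomorphic in the unit disc and vanishes at $t=0$. So it pairs to zero with $\fu$, even after conjugation by a constant. The same is true of $b_s^{-1}db_s$.

For (4), the map $\phi_s$ is homotopic to $\phi_0=\gamma(t+z)\gamma(z)^{-1}$. Now move $z$ to $0$ in the first factor and to $1$ in the second. We reach $\gamma(t)\gamma(1)^{-1}$, and Theorem \ref{T:KK} applies.
\end{proof}

\subsection{The two ends of the family}
For $A\in V\otimes\bar V$ and $y\in\bigwedge^\ell(\fa/\fb)$, write
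\[
A[y]=\sum_{I,J}A_{IJ}\ip{e_I}{y}\overline{\ip{e_J}{y}}.
\]
In particular $(v\otimes\bar v)[y]=|\ip vy|^2$.

\begin{thm}\label{T:integral}
We have
\[
j_w^x=\varkappa\int_{SU(2)^\ell}\Psi\big[b_1^{-1}Y(k,z,\bar z)\big]\,dk.
\]
By \eqref{E:Psi}, the integrand is a sum of squares with positive coefficients.
\end{thm}
\begin{proof}
Since $\phi_1$ is unitary, $\phi_1^*\bar e_J$ is the conjugate of $\phi_1^*e_J$. Lemmas \ref{L:Omega} and \ref{L:family}(3) give
\begin{align}\label{E:Dherm}
D_{IJ}(k,1)=\ip{e_I}{b_1^{-1}Y}\overline{\ip{e_J}{b_1^{-1}Y}}.
\end{align}
Now use \eqref{E:family}.
\end{proof}

At $s=0$ the formula has signs, but it is finite and every nonzero term carries a certificate. For $X\in\fu/t^{N_0+1}\fg[t]$ and $d\le N_0$, put
\[
\J_d(k,X,z,q)=\ip{\Pi_d\exp(\ad X)\,e_x}{Y(k,z,q)}.
\]
Write $k$ in exponentiated Euler angles, and write $z=z_1+\ii z_2$ and $q=z_1-\ii z_2$. Regard all of these, and a new variable $y$, as independent complex variables. Let $\J$ be $\sum_{d\le N_0}y^d\J_d$, multiplied by the monomial in $z$ and the Euler variables needed to make it a polynomial. It has $\poly$ variables and degree $\poly$. Its coefficients have a common denominator $2^{\poly}$, and it can be evaluated in polynomial time.

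\begin{prop}\label{P:alt}
The number $j_w^x$ is an average in which, from any nonzero term, one can compute in polynomial time a point where $\J\neq0$.
\end{prop}
\begin{proof}
Take $s=0$ in \eqref{E:family}, with any fixed admissible $z$. By Lemma \ref{L:family}(2), only degrees $d\le N_0$ occur, and Lemma \ref{L:cub}(1) turns the integral into a finite sum. Use \eqref{E:Psi}, and expand $\bar v$ as in Lemma \ref{L:growth}. By Lemma \ref{L:family}(3), every term has a factor $\ip v{Y(k,z,0)}$.

If $v$ has degree $d$, then it is the coefficient of $c_1\dotsm c_j$ in
\[
\Pi_d\exp(c_j\ad e_{a_j})\dotsm\exp(c_1\ad e_{a_1})\,e_x.
\]
Extract this coefficient by interpolation in each $c_i$. Every term then has a factor $\J_d(k,X,z,0)$, where $X$ is the logarithm of the product of exponentials. If this factor is nonzero, then $\J\neq0$ for some $y\in\{0,\dots,N_0\}$.
\end{proof}

\section{The positive formula}

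\subsection{Exact truncation}
Let $\widetilde D_{IJ}(k)$ be the value at $s=1$ of the Taylor polynomial of $D_{IJ}(k,s)$ of order $N-N_0$. The series in \eqref{E:family} converges uniformly, and its integral does not depend on $s$. So we may replace $D_{IJ}$ by $\widetilde D_{IJ}$ without changing the integral. By Lemma \ref{L:family}(2), only degrees $d\le N$ remain and the integrand becomes a polynomial of degree $N^{O(1)}$. Lemma \ref{L:cub}(1) gives the exact identity
\begin{align}\label{E:trunc}
j_w^x=\varkappa\sum_k\wt(k)\sum_{\deg I\le N}\Psi_{IJ}\widetilde D_{IJ}(k),
\end{align}
where $k$ runs over a grid of $N^{\poly}$ nodes. From here on $V$ and $\Psi$ are truncated to degrees at most $N$.

For each node, round the coordinates of degree at most $N$ of the vectors $b_1^{-1}Y_j(k,z,\bar z)$ to dyadic numbers, with error at most $2^{-N}$. Let $\widehat Y(k)$ be the wedge of the rounded vectors.

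\begin{lem}\label{L:trunc}
We have $j_w^x=\varkappa\sum_k\wt(k)\,\Psi[\widehat Y(k)]+\mathcal E_1$, where $\mathcal E_1$ is an average with bound $\exp(\poly\sqrt N-\delta N/4)$.
\end{lem}
\begin{proof}
By Lemma \ref{L:family}(1), Cauchy's estimate and \eqref{E:Dherm}, the efficient number
\[
\widetilde D_{IJ}(k)-\ip{e_I}{\widehat Y(k)}\overline{\ip{e_J}{\widehat Y(k)}}
\]
is at most $2^{\poly}e^{-\delta N/4}$ in absolute value. There are $N^{\poly}$ triples $(k,I,J)$. Apply Lemma \ref{L:growth} and \eqref{E:trunc}.
\end{proof}

\subsection{Replacing $\Psi$ by group elements}
The numbers $\ip v{\widehat Y}$ arising from \eqref{E:Psi} are signed sums of exponentially many determinants. In contrast, $\ip{ge_x}{\widehat Y}$ is a single determinant when $g$ is an automorphism of $\fu$. We therefore rewrite $\Psi$ in terms of automorphisms.

Let $y$ be a real vector with two coordinates $y_a',y_a''$ for each $e_a$ of degree at most $N$, and one coordinate $y_j$ for each $H_j$. Put
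\[
g(y)=\exp\Big(\sum_a(y_a'+\ii y_a'')\,\ad e_a\Big)\prod_j(1+y_j)^{\ad H_j}.
\]
For $0<\eps<1$, let $\Lambda$ multiply a vector of weight $\eta$ by $(1-\eps^2)^{2(\rho,\eta)}$, and put $g_y=\Lambda\,g(\eps y)$. Write $\pi(g)=g\otimes\bar g$ for the action on $V\otimes\bar V$.

\begin{prop}\label{P:walk}
There are integers $M,\eps^{-1}=N^{O(1)}$, a product $\wt(y)$ of Gaussian rules as in Lemma \ref{L:cub}(2) with $D\ge N$, and a function $\chi$ on its nodes, with the following properties. The function $\chi-\frac12$ is a positive average. If
\[
P=\sum_y\wt(y)\,\chi(y)\,\pi(g_y),
\]
then $\Psi$ differs from
\begin{align}\label{E:walk}
\Psi'=\sum_{d\le N}\pi(\Pi_d)\,P\Big(\Psi_0+\sum_{h>h_0}\pi(\Pi^h)\,P^M\Psi_0\Big)
\end{align}
by an average with bound $2^{-N}$.
\end{prop}

The proof is in Appendix \ref{S:walk}. Expanding \eqref{E:walk} writes $\Psi'[\widehat Y]$ as a sum, with positive averages as coefficients, of the numbers
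\begin{align}\label{E:squares}
\big|\ip{\Pi_d\,g_{y}e_x}{\widehat Y}\big|^2\qquad\text{and}\qquad\big|\ip{\Pi_d\,g_{y}\,\Pi^h g_{y^{(1)}}\dotsm g_{y^{(M)}}e_x}{\widehat Y}\big|^2.
\end{align}
Each bracket is a coefficient of an $\ell\times\ell$ determinant in at most two variables, which record the degree and the height. So it is efficient, by interpolation. Together with Lemma \ref{L:trunc} this gives
\begin{align}\label{E:near}
j_w^x=\varkappa\sum_k\wt(k)\,\Psi'[\widehat Y(k)]+\mathcal E,
\end{align}
where the first summand is a positive average and $\mathcal E$ is an average with bound $\exp(\poly\sqrt N-\delta N/4)$.

\subsection{Absorbing the error at a given point}
Suppose $\J$ has $\nu$ variables and degree at most $D_0$. Let $\Gamma=\{1,\dots,2\nu D_0\}^\nu$. Call a point of $\Gamma$ \emph{good} if $\J$ does not vanish there.

\begin{prop}\label{P:advice}
For a suitable power $N$ of $n$ there is an efficient number $\lambda>0$, depending only on $n$, such that $j_w^x-\lambda$ is a positive average whenever a good point is given as additional input.
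\end{prop}
\begin{proof}
We locate one piece of the first summand of \eqref{E:near} that is much larger than $\mathcal E$.

Starting from the good point, we may replace the coordinates one at a time by members of any prescribed sets of size greater than $D_0$, keeping $\J\neq0$. First make $z_1$ and $z_2$ small real numbers with $1-2\delta\le|z|\le1-\delta$. Then $q=\bar z$, and we use this $z$ in \eqref{E:near}. Next make $k$ a node of the rule in \eqref{E:trunc}. We obtain $d\le N_0$ and $X$ with $\J_d(k,X,z,\bar z)\neq0$. Counting denominators gives
\[
|\J_d(k,X,z,\bar z)|\ge N^{-\poly}.
\]

Now consider
\[
F=\ip{\Pi_d\,b_1g_ye_x}{Y(k,z,\bar z)}.
\]
It depends only on the Cartan coordinates of $y$ and the coordinates of degree at most $N_0$. Call these the low coordinates; there are $\poly$ of them. Set the $y_j$ and the low $y_a''$ equal to $0$. Then $F$ is a polynomial of degree $\poly$ in the low $y_a'$.

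Write $b_1\Lambda=u\Lambda'$ with $u$ unipotent and $\Lambda'$ diagonal. In degrees at most $N_0$, the equation
\[
u\,\Lambda'g(\eps y)\Lambda'^{-1}=\exp(\ad X)
\]
has a complex solution $y'$ of size at most $N^{\poly}$. At this solution $|F|\ge2^{-\poly}|\J_d|$.

Replace its coordinates one at a time by a node $j/R$, $0\le j\le\deg F$, at which $|F|$ is within a factor $2$ of the largest. By Lagrange interpolation each step loses a factor of at most $N^{\poly}$. Computing with polynomially many digits, we thus find nodes for all low coordinates at which $|F|\ge N^{-\poly}$. For large $N$, the same lower bound holds for $\ip{\Pi_dg_ye_x}{\widehat Y(k)}$, which differs from $F$ by at most $2^{-N}N^{\poly}$.

In \eqref{E:near}, collect the terms of the first kind in \eqref{E:squares} that have this $k$, this $d$ and these low coordinates. From each take only the summand $\frac12$ of $\chi=\frac12+(\chi-\frac12)$. The weights of the remaining coordinates sum to $1$. So the collected terms add up to an efficient number $\lambda'\ge N^{-\poly}$, by the lower bounds in Lemma \ref{L:cub}. The other terms still form a positive average.

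Choose $N$ so large that, for some power $\lambda$ of $\frac12$ depending only on $n$, we always have $\lambda'\ge2\lambda$ and $\mathcal E$ has bound $\lambda$. This is possible because $N^{-\poly}$ eventually exceeds any fixed multiple of $\exp(\poly\sqrt N-\delta N/4)$, as the exponent of $N$ in $n$ grows. Then $\lambda'-\lambda+\mathcal E$ is a positive average, and the proposition follows.
\end{proof}

\subsection{Positivity}
It remains to dispense with the good point. We do not know how to find one deterministically, and a random point is occasionally bad. The alternating formula supplies exactly the contribution that bad samples would lose.

Let $p$ be the proportion of points of $\Gamma$ that are not good. The next lemma is the constructive form of the Schwartz--Zippel bound; compare \cite{AT}.

\begin{lem}\label{L:SZ}
Given any point $o$ with $\J(o)\neq0$, the number $p$ is an average with all terms in $[0,\frac12]$.
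\end{lem}
\begin{proof}
For $g\in\Gamma$ let $g^{(i)}=(g_1,\dots,g_i,o_{i+1},\dots,o_\nu)$. If $\J(g)=0$, there is a last index $i$ with $\J(g^{(i-1)})\neq0$. Let $n_i(g)$ be the number of values of the $i$-th coordinate that, with the other coordinates of $g$ fixed, give a zero of $\J$ with this last index equal to $i$.

These values are roots of a univariate polynomial that is nonzero at $o_i$, so $n_i(g)\le D_0$. The number $n_i(g)$ is computed by trying all values. Finally, $p$ is the mean over $g\in\Gamma$ of $\sum_in_i(g)/(2\nu D_0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
By Proposition \ref{P:Peterson} it suffices to show that $j_w^x$ is a positive average. Let $f(\iota)$ be the terms of the average in Proposition \ref{P:alt}. Choose $L=N^{O(1)}$ with $2^{-L}(\lambda+|f(\iota)|)\le\lambda$ for all $\iota$. We have the identity
\begin{align}\label{E:final}
j_w^x=(1-p^L)(j_w^x-\lambda)+\frac1{m!}\sum_{\iota=1}^{m!}\Big[(1-p^L)\lambda+p^Lf(\iota)\Big].
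\end{align}

The first summand is an average over $L$-tuples of points of $\Gamma$. A tuple with no good point contributes $0$. Any other tuple contributes $j_w^x-\lambda$, expanded by Proposition \ref{P:advice} at its first good point. So the first summand is a positive average.

Consider the bracket indexed by $\iota$. If $f(\iota)=0$, it equals $\lambda$ times the proportion of tuples containing a good point, which is a positive average. If $f(\iota)\ne0$, Proposition \ref{P:alt} provides a point where $\J\neq0$. By Lemma \ref{L:SZ}, $p^L$ is then an average of terms $p'\in[0,2^{-L}]$. The bracket is the average of the numbers $\lambda-p'(\lambda-f(\iota))$, and these are nonnegative by the choice of $L$.

Thus \eqref{E:final} is a positive average.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:GW}]
The Peterson--Woodward formula \cite{W} equates an invariant of $G/P$ with one of $G/B$. The lifted degree is found by choosing a minuscule representative in each simple factor of the Levi subgroup, which takes polynomial time.

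For $G/B$, the coefficient of $q^d\sigma^w$ in $\sigma^u*\sigma^v$ equals $d_{ut_\mu,vt_\mu}^{wt_{2\mu+d}}$ whenever $\mu$ and $2\mu+d$ are regular antidominant \cite{P,LS1}. By the grading, a nonzero invariant has $d$ polynomially bounded in the rank. So $\mu$, and with it all the lengths, can be taken polynomially bounded in the rank. Apply Theorem \ref{T:main} and enlarge the factorial.
\end{proof}

\appendix

\section{Proof of Lemma \ref{L:cub}}\label{S:cubature}
(1) After averaging over the two outer Euler angles, a polynomial on $SU(2)$ becomes a polynomial in $\cos^2\theta$, where $\theta$ is the middle angle. The variable $\cos^2\theta$ is uniform on $[0,1]$.

For the outer angles, start with $2D+1$ equally spaced nodes. For the middle angle, start with Fej\'er's rule at $D+1$ Chebyshev nodes. These rules are interpolatory. Their weights are at least $D^{-O(1)}$, and their interpolation matrices in the Fourier and Chebyshev bases have inverses of norm $D^{O(1)}$. Move each node by at most $D^{-c}$ to a small rational point of the unit circle, with $c$ a large constant. The interpolatory weights remain at least $D^{-O(1)}$, and Lagrange's formula shows that they are efficient.

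(2) Give $j/R$ the weight $R^{-1}$ times the Gaussian density at $j/R$, rounded up to a multiple of $2^{-2R}$. Take $R$ to be a sufficiently large power of $N$. By Poisson summation and the Gaussian tail bound, the moments of order at most $D$ are correct to within $2^{-R}$.

Correct them exactly by changing the weights at $0,1/R,\dots,D/R$. By Lagrange's formula the changes are efficient and at most $R^{O(D)}2^{-R}$. So these weights remain at least $R^{-2}$. \qed

\section{Proof of Proposition \ref{P:walk}}\label{S:walk}
The idea is that $\Psi$ is harmonic for a diffusion on a solvable group; compare the treatment of Whittaker functions in \cite{BO}. We replace one step of the diffusion by a finite rule, in the spirit of \cite{LV}, using an Edgeworth expansion.

We choose an integer $Q\ge N$ at the end. The letter $C$ denotes various quantities $N^{O(1)}$ that do not depend on $Q$. The truncated space $V\otimes\bar V$ has dimension at most $2^C$.

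\subsection{The differential equation}
Let elements of the real Lie algebra act on $V\otimes\bar V$ through the derivative of $\pi$. Let $\rho^\sharp$ act on weights $(\eta,\eta')$ by $(\rho,\eta+\eta')$. Put
\[
\cL_0=\sum_a\frac{e_a^2+(\ii e_a)^2}{4\|e_a\|^2}+\sum_j\frac{H_j^2}{8(H_j,H_j)},\qquad\cL=\cL_0-\tfrac12\rho^\sharp.
\]
The first sum acts as $\sum_a\ad e_a\otimes\overline{\ad e_a}/\|e_a\|^2$, which raises heights. The rest of $\cL$ acts on weights $(\eta,\eta')$ by the scalar $-\frac14\sigma(\eta,\eta')$, where
\[
\sigma(\eta,\eta')=2\tau(\eta)+2\tau(\eta')+\tfrac12(\eta-\eta',\eta-\eta')\in\Z_{\ge0}.
\]
In particular \eqref{E:Psi} gives $\cL\Psi=0$.

Let $\mathcal D$ be the differential operator in the coordinates $y$ obtained by adding the left-invariant operator $\cL_0$ to half the vector field of the derivation $\rho^\sharp$. It acts on the matrix function $\pi(g(y))$ by $A\mapsto A\cL_0+\frac12[\rho^\sharp,A]$. Put $\vartheta=-4\log(1-\eps^2)$, so that $\pi(\Lambda)=e^{-\vartheta\rho^\sharp/2}$. As formal series in $\eps$,
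\begin{align}\label{E:heat}
e^{\vartheta\cL}=\pi(\Lambda)\,\big(e^{\vartheta\mathcal D}\pi(g(\cdot))\big)(0).
\end{align}
Indeed, $e^{\vartheta\rho^\sharp/2}e^{\vartheta\cL}$ and the last factor solve the same differential equation in $\vartheta$, with the same initial value.

At $y=0$ the second order part of $\mathcal D$ is $\frac18\sum_iv_i\partial_i^2$, with small $v_i>0$. The left-invariant vector fields are given by the series $\ad X/(1-e^{-\ad X})$ and by powers of the $1+y_j$. Hence the degree $j$ part of the coefficients of $\mathcal D$ is an explicitly indexed sum of at most $C^{j+1}$ monomials, with efficient coefficients of size at most $C^{j+1}$.

\subsection{The density $\chi$}
Let $\E$ denote expectation over independent centered Gaussians $y_i$ with variances $v_i$. We seek polynomials $\chi_0=1,\chi_1,\chi_2,\dots$ such that, for every power series $f$,
\begin{align}\label{E:edge}
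\E\Big[\sum_i\eps^i\chi_i(y)\,f(\eps y)\Big]=(e^{\vartheta\mathcal D}f)(0).
\end{align}
Both sides equal $f(0)$ at $\eps=0$. It therefore suffices that applying $\eps\,\partial_\eps$ to the left side has the same effect as replacing $f$ by $8\eps^2(1-\eps^2)^{-1}\mathcal Df$.

After rescaling $y$ by $\eps$, the latter operator becomes
\[
\sum_iv_i\partial_i^2+\sum_{j\ge1}\eps^jR_j.
\]
Here $R_j$ is a sum of at most $C^j$ terms, each a product of at most $j+2$ operators $y_i$ or $\partial_i$ with a coefficient of size at most $C^j$. The operator $\mathcal N=\sum_i(y_i\partial_i-v_i\partial_i^2)$ is self-adjoint for $\E$, and it multiplies a product of Hermite polynomials by its total degree. So \eqref{E:edge} holds if we define
\[
\chi_i=(i+\mathcal N)^{-1}\sum_{j=1}^iR_j^*\chi_{i-j}.
\]

Then $\deg\chi_i\le3i$. Each of $y_i$ and $\partial_i^*$ sends a product of Hermite polynomials to a combination of at most two such products. Unfolding the recursion for $i\le Q$ therefore writes $\chi_i$ as an explicitly indexed sum of at most $C^i$ products of Hermite polynomials, with efficient coefficients of size at most $(CQ)^{3i}$.

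Use the rule of Lemma \ref{L:cub}(2) with $D=3Q$ in each coordinate. On its nodes, $\chi_i$ is an average with bound $A^i$, for some integer $A=(CQ)^{O(1)}$ with $A\ge R$. Put
\[
\eps=\frac1{4A},\qquad\chi=\sum_{i\le Q}\eps^i\chi_i.
\]
Then $\chi-1$ is an average with bound $\frac13$. Hence $\chi-\frac12$ is a positive average.

\subsection{One step}
Regard $P$ as a function of $\eps$, and let $P^{\mathrm{Tay}}$ be its Taylor polynomial of order $Q$. By \eqref{E:heat}, \eqref{E:edge} and the exactness of the cubature, $P^{\mathrm{Tay}}$ is also the Taylor polynomial of $e^{\vartheta\cL}$. In particular $P^{\mathrm{Tay}}\Psi=\Psi$.

Each term of each entry of $P$ is an explicit rational function of $\eps$, bounded by $2^C$ on the complex disc of radius $1/(2A)$. There are at most $Q^C$ nodes. Apply Cauchy's estimate term by term. It shows that $P$ is an average with bound $Q^C$, and that $P-P^{\mathrm{Tay}}$ is an average with bound $2^{-Q}Q^C$.

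Call an average with a bound of the form $2^{-Q}Q^C$ \emph{negligible}. By Lemma \ref{L:growth}, $P\Psi-\Psi$ is negligible. Moreover
\[
P=P_0+P_1+P_2,
\]
where $P_0$ is diagonal with entries $(1-\eps^2)^{\sigma(\eta,\eta')}$, $P_1$ is diagonal and negligible, and $P_2$ strictly raises the total height and has bound $Q^C$.

\subsection{Many steps}
All the vectors we consider lie in $U(\fu)e_x\otimes\overline{U(\fu)e_x}$, which $P$ preserves. So we may delete the rows and columns involving a weight $\eta\ne\eta_x$ with $\tau(\eta)=0$. After this, $\sigma\ge2$ everywhere except at $(\eta_x,\eta_x)$.

Put $M=Q\eps^{-2}$. A nonzero monomial in the expansion of $(P_0+P_1+P_2)^j$ has at most $C$ factors $P_2$. Hence, for $j\le M$ and $Q$ large, $P^j$ is an average with bound $Q^C$. The vector $\Psi-\Psi_0$ has no component of weight $(\eta_x,\eta_x)$. So $P^M(\Psi-\Psi_0)$ has bound $Q^C(1-\eps^2)^{M}$ and is negligible. It follows that
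\[
\Psi-P^M\Psi_0=P^M(\Psi-\Psi_0)-\sum_{j<M}P^j(P\Psi-\Psi)
\]
is negligible.

Since $\Psi$ is block diagonal by weight, we have
\[
\Psi=\sum_d\pi(\Pi_d)\Psi\qquad\text{and}\qquad\Psi=\Psi_0+\sum_{h>h_0}\pi(\Pi^h)\Psi.
\]
In the first identity replace $\Psi$ on the right by $P\Psi$. Then insert the second identity, and replace its last $\Psi$ by $P^M\Psi_0$. This shows that $\Psi-\Psi'$ is negligible. Finally, choose $Q=N^{O(1)}$ with $2^{-Q}Q^C\le2^{-N}$. \qed

\section{An example of Theorem \ref{T:integral}}
\begin{ex}
Let $G=SL_2$ and $w=r_0$. For $x=r_i$ we have $\varkappa=1$ and
\[
\Psi=\sum_a(\Lambda_i,\beta_a)\,\frac{e_a\otimes\bar e_a}{\|e_a\|^2},
\]
where $\Lambda_i$ is the affine fundamental weight. Put $p=|z|^2$ and $u=|k_{12}|^2$, so that $u$ is uniform on $[0,1]$.

Let $e,f$ be the standard root vectors of $\mathfrak{sl}_2$. The vector $E=\Ad(b_1^{-1}\gamma(z))e$ has norm $1$. Its components along $f$ and $e$ have absolute values $y$ and $1-y$, where $y=up/(1-u+up)$. We compute
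\[
b_1^{-1}Y=E\cdot\Big((\bar z-z^{-1})+(1-p)\sum_{m\ge1}(-z)^{m-1}t^{-m}\Big).
\]
For $x=r_0$ the integrand is $(1-p)^2\sum_{m\ge1}mp^{m-1}=1$. For $x=r_1$ it is
\[
1+(1-p)(2y-1)+\frac{(1-p)^2y^2}{p}=\frac{p}{(1-(1-p)u)^2}.
\]
Both have integral $1$ for every $p$. This agrees with the known expansion $j_{r_0}^{r_0}=j_{r_0}^{r_1}=1$.
\end{ex}

\end{document}
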